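# GR(1) Games and All Fixed ω-Regular Games in Near-Quadratic Time

Claude

*Autonomous unpublished manuscript*

## Abstract

We solve GR(1) games with $n$ vertices, $k_1$ assumptions and $k_2$ guarantees in deterministic time $O(k_1k_2n^2\log n)$. The best previous bound in terms of $n$ was $O(k_1k_2n^{2.5})$. The same algorithm solves parity games with any fixed number $d$ of priorities in time $O(n^2\log^{\lfloor d/2\rfloor}n)$. For $d\ge4$ no subcubic bound was known. Hence games with any fixed ω-regular objective, and model checking of any fixed μ-calculus formula, take $\tilde O(n^2)$ time. On dense graphs this is linear in the input size up to logarithmic factors.

All these bounds follow from one theorem about Muller conditions, in which the running time is linear in the number of leaves of the Zielonka tree. We also obtain near-quadratic algorithms for graceful GR(1) synthesis and for maintaining a GR(1) solution while assumptions are dropped.

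## 1. Introduction

Reactive synthesis reduces to solving games on graphs, and a central case is the GR(1) objective [3]
$$\bigwedge_{i=1}^{k_1}\mathsf{GF}A_i\ \Rightarrow\ \bigwedge_{j=1}^{k_2}\mathsf{GF}G_j .$$
Here $\mathsf{GF}K$ means that the vertex set $K$ is visited infinitely often. Refinements of GR(1) synthesis solve many related games. For example, the adaptive controllers of Krishna, Mallik and Suman [19] are built from the solutions of $2^{k_1+k_2}$ obliging games. We study the cost of solving such games.

### Previous results

Let the graph have $n$ vertices and $m$ edges. The notation $\tilde O$ hides factors polylogarithmic in $n$.

- **Büchi games.** Chatterjee and Henzinger [6] improved the classical $O(mn)$ bound to $O(n^2)$.
- **Three priorities.** Jurdziński [15] gave $O(mn)$. Chatterjee, Henzinger and Loitzenbauer [7] gave $O(n^{2.5})$.
- **GR(1).** Juvekar and Piterman [17] gave $O(k_1k_2mn)$. Chatterjee, Dvořák, Henzinger and Loitzenbauer [5] gave $O(k_1k_2n^{2.5})$, and noted that their conditional lower bounds do not match it.
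- **A fixed number $d\ge4$ of priorities.** The best bound is $\tilde O(mn)$ [11, 16], which is cubic on dense graphs. Polynomial algorithms for unbounded $d$ were announced in 2026, but the explicit exponents in [22] exceed 150.
- **Streett and Emerson–Lei games.** Hausmann, Jurdziński and Piterman [12] solve Streett games with $k$ pairs in time $O(mk\log k\cdot k!\cdot u)$, where $u\approx n\binom{\lceil\log n\rceil+k-1}{k-1}$ is the size of a universal tree. They prove a similar bound for Emerson–Lei games.

A 2014 preprint of Klein [18] claims $O(n^2)$ for three priorities. We have not been able to confirm this claim, and the later journal paper [7] still presents $O(n^{2.5})$ as the best bound. The claim does not cover four or more priorities, and the usual product construction would turn it into $O(k_1^2k_2^2n^2)$ for GR(1).

### New results

We show that quadratic time suffices, up to logarithmic factors, for every fixed ω-regular objective.

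| Objective | Previous bound | This paper |
|---|---|---|
| GR(1) | $O(k_1k_2\min(mn,n^{2.5}))$ | $O(k_1k_2n^2\log(2m/n))$ |
| Parity, 3 priorities | $O(\min(mn,n^{2.5}))$ | $O(n^2\log(2m/n))$ |
| Parity, fixed $d\ge4$ | $\tilde O(mn)$ | $O(n^2\log^{\lfloor d/2\rfloor}n)$ |
| Parity, $d=o(\log n)$ | $mn^{1+o(1)}$ | $n^{2+o(1)}$ |
| Streett, $k$ pairs | $m\cdot k!\,u\,\mathrm{poly}(k)$ | $n\log n\cdot k!\,u\,\mathrm{poly}(k)$ |
| Fixed ω-regular objective or μ-calculus formula | $\tilde O(mn)$ | $\tilde O(n^2)$ |

We also solve each obliging game of [19] in time $O(k_1(k_1+k_2)n^2\log^2n)$. Finally, we maintain the solution of a GR(1) game while assumptions are dropped, in total time $O(k_1k_2n^2\log n)$.

### The idea

A progress measure algorithm [15, 16] raises the rank of each vertex through a range of $N$ values. It rescans the incident edges whenever a rank changes, which costs $mN$. We reduce this to about $nN\log n$ in three steps.

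First, we store the *exact* minimum or maximum of the successors' ranks as a separate variable. Every edge then imposes an inequality between two variables, including the edges that the winning strategy does not use.

Second, we prove that a progress measure exists whose values are *spread out*: no interval of a fixed binary hierarchy holds more values than its length.

Third, spread permits a pigeonhole inference. If too many variables known to be at most $b$ have reached an interval, then $b$ must lie beyond that interval. So as soon as $b$ has done too much work in an interval, it can skip the rest of it.

The counters that implement the third step are adapted from the incremental topological ordering algorithm of Bender, Fineman, Gilbert and Tarjan [2]. There the vertices of an acyclic graph can all be given distinct values. In a game many values may be forced to coincide, so the existence of a spread solution needs a proof.

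## 2. The main theorem

An *arena* is a directed graph $(V,E)$ with $n$ vertices and $m$ edges in which every vertex has a successor. Each vertex belongs to Eve or Adam, and its owner chooses the next vertex. A *play* is an infinite path, and an *objective* is a set of plays. Eve's *winning region* is the set of vertices from which she can force the play into the objective.

For $S\subseteq V$, let $\mathrm{Pre}(S)$ consist of Eve's vertices with some successor in $S$ and Adam's vertices with all successors in $S$. Logarithms are binary. We use a unit-cost RAM whose words are long enough to address the memory used.

All trees are ordered and have all their leaves at the same depth. The *height* $\mathrm{ht}(s)$ of a node is its distance to the leaves below it. A node counts as lying below itself.

A **condition tree** is a tree $Z$ of height $2h$, with $h\ge1$, in which each non-root node $c$ carries a set $K_c\subseteq V$. Let $K^*_s$ be the union of these sets along the path from the root to $s$, including $s$. A play **settles at** $s$ if

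- it visits $K^*_s$ only finitely often, and
- it visits $K_c$ infinitely often for every child $c$ of $s$.

Every play settles somewhere: descend from the root for as long as some child's set is visited only finitely often.

The tree **describes** an objective $\Phi$ if every play that settles at a node of even height is in $\Phi$, and no play that settles at a node of odd height is in $\Phi$. Membership in $\Phi$ then depends only on the set of vertices visited infinitely often. So $\Phi$ is prefix-independent and its games are determined [21].

Condition trees are a variant of Zielonka trees [9, 21]. We use four examples.

- **GR(1).** The root has one child for each $G_j$. Each such child has one leaf for each $A_i$. So $h=1$ and there are $k_1k_2$ leaves.
- **Parity.** Priorities lie in $\{0,\dots,2h\}$, and Eve wants the largest recurring priority to be even. The tree is a path, and $K_c$ is the set of vertices of priority $\mathrm{ht}(c)+1$.
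- **Streett**, $\bigwedge_{i\le k}(\mathsf{GF}R_i\Rightarrow\mathsf{GF}G_i)$. A node of even height has one child, carrying $G_i$, for each index $i$ not yet used on its branch. That child has a single child, carrying $R_i$. So $h=k$ and there are $k!$ leaves.
- **Any Muller or Emerson–Lei condition on $k$ colours.** Take its Zielonka tree. The root is labelled by all colours, and the children of a node are labelled by the maximal subsets of its label that have the opposite winner. Let $K_c$ be the set of vertices with a colour outside the label of $c$. If the root's label is losing for Eve, add a new root above it. Pad all branches to the same even length with nodes carrying $V$. Then $h\le\lfloor k/2\rfloor+1$, and there are at most $k!$ leaves [9].

**Theorem 1.** *Suppose we are given an arena, a set $F\subseteq V$, and a condition tree of height $2h$ with $z$ leaves that describes $\Phi$. A deterministic algorithm computes Eve's winning region $W$ for the objective "satisfy $\Phi$ and never visit $F$", and a winning strategy with $z$ memory states, in time*
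$$O\!\left(z\,n^2\binom{\lceil\log n\rceil+h+1}{h-1}\Bigl(h+\log\frac{2m}{n}\Bigr)\right).$$

Section 3 gives an algorithm for abstract systems of order constraints. Sections 4 and 5 encode the game as such a system. Section 6 constructs a spread solution and finishes the proof.

## 3. Solving order constraints

Let $[N]=\{1,\dots,N\}$, and write $\infty$ for $N+1$. An **order system** has a finite set $X$ of variables ranging over $[N]\cup\{\infty\}$ and three kinds of constraints.

1. There is a set $H$ of *arcs* $(a,b)$ between distinct variables. Each arc requires $a\le b$.
2. Some variables with at least one outgoing arc are *min-variables*. A min-variable $a$ requires $a=b$ for some arc $(a,b)$.
3. There are *side constraints* $b\ge\min_i f_i(a_i)$. Each $a_i$ is a variable other than $b$. Each $f_i$ is a nondecreasing map on $[N]\cup\{\infty\}$ that can be evaluated in constant time.

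Let $\sigma$ be the total number of terms in the side constraints, and let $\deg(b)$ be the number of arcs entering $b$.

For $t\in[N]$, let $2^{\nu(t)}$ be the largest power of two dividing $t$, and put
$$I_t=\{r\in[N]:|r-t|<2^{\nu(t)}\}.$$
Every nonempty interval $J\subseteq[N]$ has a unique element maximizing $\nu$, because between two numbers with the same $\nu$ lies one with larger $\nu$. Call this element $\mathrm{peak}(J)$. We have
$$\mathrm{peak}(J)\in I_t\ \Longrightarrow\ J\subseteq I_t. \tag{1}$$
Indeed, all elements of $I_t$ have $\nu\le\nu(t)$, while $t\pm2^{\nu(t)}$ are multiples of $2^{\nu(t)+1}$. So $J$ meets $I_t$ and contains neither of those two numbers.

A solution $\mu$ is **spread** if, for all $b\in X$ and $t\in[N]$,
$$\bigl|\{a:(a,b)\in H,\ \mu(a)\in I_t\}\bigr|\le|I_t|.$$

**Lemma 2.** *One can compute a solution $\ell$ that satisfies $\ell\le\mu$ for every spread solution $\mu$, in time*
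$$O\Bigl(|H|+N\bigl(|X|+\sigma+\textstyle\sum_{b\in X}\log(1+\deg b)\bigr)\Bigr).$$
*The same guarantee can be maintained while side constraints, and arcs that do not leave a min-variable, are added. The total time is then the bound for the final system.*

**Proof.** The algorithm stores a value $\ell(a)$ for each variable and a *stamp* $\mathrm{st}(e)$ for each arc, all initially 1. It also stores counters $\mathrm{cnt}(b,t)$ for $b\in X$ and $t\in[N]$, all initially 0. Values only increase, and $\mathrm{st}(a,b)\le\ell(b)$ always holds.

An arc $e=(a,b)$ is

- *asleep* if $\ell(a)<\mathrm{st}(e)$;
- *tight* if $\ell(a)=\mathrm{st}(e)=\ell(b)$;
- *active* otherwise.

Apply the following rules in any order until none applies.

> **Rule A.** Examine an active arc $e=(a,b)$:
> 1. Raise $\ell(b)$ to $\max(\ell(a),\ell(b))$.
> 2. Let $r=\mathrm{st}(e)$ and $r'=\ell(b)$. Set $\mathrm{st}(e)=r'$.
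> 3. If $r'\le N$, let $t=\mathrm{peak}([r,r'])$ and increment $\mathrm{cnt}(b,t)$. If this counter now exceeds $2|I_t|$, raise $\ell(b)$ to $1+\max I_t$.
>
> **Rule B.** If all arcs leaving a min-variable $a$ are asleep, increment $\ell(a)$.
>
> **Rule C.** If a side constraint $b\ge\min_i f_i(a_i)$ is violated, increment $\ell(b)$.

In Rule A the arc is active, so $r\le\ell(a)$ and $r<r'$. If a counter is incremented, then $[r,r']\subseteq I_t$ by (1). The intervals $[r,r']$ from successive examinations of one arc share only endpoints. Hence **each arc contributes at most 2 to any one counter**.

*The output is a solution.* At termination every arc is asleep or tight, so its inequality holds. Every min-variable has a tight outgoing arc, and all side constraints hold.

*The output is below every spread solution $\mu$.* We show that each step preserves $\ell\le\mu$. For Rule C and step 1 of Rule A this follows from monotonicity.

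In Rule B, choose an arc $(a,b)$ with $\mu(a)=\mu(b)$. It is asleep, so
$$\mu(a)=\mu(b)\ge\ell(b)\ge\mathrm{st}(a,b)>\ell(a).$$

In step 3 of Rule A, suppose $\mathrm{cnt}(b,t)>2|I_t|$. Then more than $|I_t|$ distinct arcs $(a,b)$ have contributed to this counter. Each of them satisfies $\mu(a)\ge\ell(a)\ge\min I_t$. Since $\mu$ is spread, one of them satisfies $\mu(a)>\max I_t$. Therefore $\mu(b)\ge1+\max I_t$.

*Number of examinations.* Each arc is examined at most once with $r'=\infty$. Every other examination increments a counter.

Once $\mathrm{cnt}(b,t)$ exceeds $2|I_t|$, the value $\ell(b)$ lies beyond $I_t$, so this counter is never incremented again. Since $|I_t|<2^{\nu(t)+1}$, we get
$$\mathrm{cnt}(b,t)\le\min\bigl(2^{\nu(t)+2},\,2\deg b\bigr).$$
At most $N/2^i$ numbers $t\in[N]$ have $\nu(t)=i$. Thus
$$\sum_t\mathrm{cnt}(b,t)\le N\sum_{i\ge0}\min\Bigl(4,\frac{2\deg b}{2^i}\Bigr)=O\bigl(N\log(1+\deg b)\bigr).$$

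*Implementation.* Perform every raise by unit increments, of which there are at most $N|X|$. Store the arcs in doubly linked lists as follows.

- An asleep arc $e=(a,b)$ is in a bucket indexed by $(a,\mathrm{st}(e))$.
- A tight arc is in a list at each of its endpoints.
- An active arc is in a global work list.

When $\ell(a)$ is incremented, all tight arcs at $a$ become active, and the arcs in bucket $(a,\ell(a))$ become tight or active. No other arc changes status. Between two examinations, an arc can only move forward in the order asleep, tight, active. So the list operations cost $O(1)$ per increment, per arc and per examination. Counting the non-asleep outgoing arcs of each variable detects when Rule B applies.

For each side constraint, count the terms with $f_i(\ell(a_i))\le\ell(b)$. Recheck a term whenever one of its two variables is incremented. This detects when Rule C applies, at total cost $O(N\sigma)$.

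Finally, let $i$ be the highest bit in which $r-1$ and $r'$ differ. Then $\mathrm{peak}([r,r'])=2^i\lfloor r'/2^i\rfloor$. This takes constant time with a table of size $O(N)$.

*Additions.* Give each new arc stamp 1 and resume the rules. A spread solution of the enlarged system is a spread solution of every earlier system, so all earlier raises remain valid. The time analysis is unchanged. ∎

## 4. A tree of ranks

We use the recursive universal tree of Jurdziński and Lazić [16], with a buffer added after each subtree.

For $g\ge1$ and $j\ge0$, define a tree $U(g,j)$ of height $g$. The tree $U(1,j)$ is a root with $2^{j+1}$ leaves. For $g\ge2$, the list of subtrees under the root of $U(g,j)$ is
$$\mathcal L(g,j)=\mathcal L(g,j-1),\ \ U(g-1,j),\ \ \mathrm{Buf}(g-1,j),\ \ \mathcal L(g,j-1).$$
Here $\mathcal L(g,-1)$ is empty, and $\mathrm{Buf}(g-1,j)$ is any tree of height $g-1$ with $2^j$ leaves.

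**Lemma 3.** *The tree $U(g,j)$ has between $2^j$ and $3\cdot2^j\binom{j+g}{g-1}$ leaves. Let $w_1,\dots,w_k$ be positive integers with sum at most $2^j$. Then there are disjoint intervals of leaves, ordered from left to right as*
$$M_1<B_1<M_2<B_2<\dots<M_k<B_k,$$
*with $|M_q|,|B_q|\ge w_q$. If $g\ge2$, each interval is the leaf set of a child of the root, and $M_q$ is the leaf set of a copy of $U(g-1,j_q)$ with $2^{j_q}\ge w_q$.*

**Proof.** The number of leaves satisfies $u(1,j)=2^{j+1}$ and, for $g\ge2$,
$$u(g,j)=2u(g,j-1)+u(g-1,j)+2^j,\qquad u(g,-1)=0.$$
So $u(g,j)\ge2^j$ for $j\ge0$. Induction with Pascal's rule gives $u(g,j)\le2^j\bigl(3\binom{j+g}{g-1}-1\bigr)$.

For $g=1$, take consecutive intervals of lengths $w_1,w_1,w_2,w_2,\dots$

For $g\ge2$, use induction on $j$. An empty sequence needs nothing. Otherwise let $q$ be the first index at which the prefix sum exceeds half the total. Use the two middle subtrees for $M_q$ and $B_q$. The weights before $q$ sum to at most $2^{j-1}$, and so do those after $q$. If $j=0$, both sequences are empty. If $j>0$, they fit into the two copies of $\mathcal L(g,j-1)$. ∎

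Fix $U=U(h,\lceil\log n\rceil+1)$. Number its leaves $1,\dots,N$ from left to right and call them *ranks*. By Lemma 3,
$$2n\le N\le12n\binom{\lceil\log n\rceil+h+1}{h-1}. \tag{2}$$

Let $0\le p\le2h$, and let $r,t$ be ranks. Compare the ancestors of $r$ and $t$ at height $\lfloor p/2\rfloor$. Write $r\rhd_p t$ if the ancestor of $r$ is strictly to the right of the ancestor of $t$, or if $p$ is even and the two ancestors coincide.

Let $f_p(t)$ be the least $r$ with $r\rhd_p t$, or $\infty$ if there is none, and put $f_p(\infty)=\infty$. Each $f_p$ is nondecreasing. For $r\in[N]$, the inequality $r\ge f_p(t)$ holds exactly when $t\ne\infty$ and $r\rhd_p t$. All the maps $f_p$ can be tabulated in time $O(hN)$.

## 5. The order system of a game

For a leaf $\lambda$ of $Z$ and a vertex $v$, we define a priority $p(\lambda,v)$ and a next leaf $\delta(\lambda,v)$. This is a variant of the Zielonka-tree automaton [4].

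If $v\notin K^*_\lambda$, put $p(\lambda,v)=0$ and $\delta(\lambda,v)=\lambda$. Otherwise let $c$ be the highest node on the branch of $\lambda$ with $v\in K_c$, and put $p(\lambda,v)=\mathrm{ht}(c)+1$.

- If this priority is odd, put $\delta(\lambda,v)=\lambda$.
- If it is even, let $\delta(\lambda,v)$ be the leftmost leaf below the cyclically next sibling of $c$. An only child is its own next sibling.

In all cases, $\lambda$ and $\delta(\lambda,v)$ have the same ancestor at height $p(\lambda,v)$.

The system has variables $x_{v,\lambda}$ and $y_{v,\lambda}$ for every vertex $v$ and leaf $\lambda$ of $Z$. It also has a variable $y_{v,c}$ for every vertex $v$ and node $c$ of odd height.

**Arcs.** Consider an edge $(v,u)\in E$ and a leaf $\lambda$.

- If Adam owns $v$, add the arc $(y_{u,\lambda},x_{v,\lambda})$.
- If Eve owns $v$, add the arc $(x_{v,\lambda},y_{u,\lambda})$ and make $x_{v,\lambda}$ a min-variable.

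**Side constraints.** For every vertex $v$, leaf $\lambda$ and node $c$ of odd height, require
$$y_{v,c}\ \ge\ \min\{y_{v,\lambda'}:\lambda'\text{ is a leaf below }c\}, \tag{3}$$
$$y_{v,\lambda}\ \ge\ \min\Bigl(f_{p(\lambda,v)}\bigl(x_{v,\delta(\lambda,v)}\bigr),\ \min_{c'}f_{\mathrm{ht}(c')}(y_{v,c'})\Bigr). \tag{4}$$
In (4), $c'$ ranges over the ancestors of $\lambda$ of odd height. For $v\in F$ we also require $y_{v,\lambda}=\infty$, which is a side constraint with a constant function.

**Lemma 4 (soundness).** *If a solution has $y_{v,\lambda}<\infty$, then $v\in W$. The solution gives a winning strategy whose memory states are the leaves of $Z$.*

**Proof.** Eve keeps a leaf $\lambda$ in memory. At vertex $v$, the *current rank* is $y_{v,\lambda}$. She keeps this rank finite by making one of two kinds of steps.

*Reading step.* Suppose the first term of (4) is at most $y_{v,\lambda}$. Eve changes her memory to $\lambda'=\delta(\lambda,v)$, and the play moves to a successor $u$. If she owns $v$, she chooses $u$ with $y_{u,\lambda'}=x_{v,\lambda'}$. If Adam owns $v$, every successor satisfies $y_{u,\lambda'}\le x_{v,\lambda'}$. The step has priority $p(\lambda,v)$.

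*Jump.* Otherwise, (3) and (4) give an ancestor $c$ of $\lambda$ of odd height and a leaf $\lambda'$ below $c$ with $y_{v,\lambda}\ge f_{\mathrm{ht}(c)}(y_{v,\lambda'})$. Eve changes her memory to $\lambda'$, and the play stays at $v$. The step has priority $\mathrm{ht}(c)$.

A step of priority $p$ from rank $r$ to rank $t$ satisfies $r\rhd_p t$. In particular, jumps strictly decrease the rank, so only finitely many occur in a row. All ranks are finite, so the play avoids $F$.

Let $p$ be the largest priority occurring infinitely often, and discard a prefix containing all larger priorities. From then on, the ancestor in $U$ of the current rank at height $\lfloor p/2\rfloor$ never moves right. If $p$ were odd, it would move left infinitely often, which is impossible. So $p$ is even.

The memory now stays below one node $s$ of $Z$ of height $p$. No vertex of $K^*_s$ is read, since that would give a priority larger than $p$.

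If $p>0$, consider the child $c$ of $s$ above the current memory leaf. Steps of priority below $p$ do not change $c$. Each step of priority $p$ reads a vertex of $K_c$ and replaces $c$ by its cyclically next sibling. So the set of every child of $s$ is visited infinitely often. If $p=0$, then $s$ has no children.

In both cases the play settles at $s$. Since $s$ has even height, the play is in $\Phi$. ∎

## 6. A spread solution exists

We construct a spread solution in which $y_{v,\lambda}$ is finite for all $v\in W$. The construction is used only in the analysis.

### 6.1 Layers

For $P\subseteq Q\subseteq V$, say that **$Q$ is winning over $P$** if, from each vertex of $Q\setminus P$, Eve can ensure that the play either reaches $P$ without leaving $Q$, or stays in $Q\setminus P$ forever and belongs to $\Phi$. This implies
$$Q\setminus P\subseteq\mathrm{Pre}(Q). \tag{5}$$
The set $W$ is winning over $\emptyset$, because a play that follows a winning strategy never leaves $W$.

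The next lemma is a form of Zielonka's decomposition [21].

**Lemma 5.** *Let $s$ be a node of positive even height, and let $c$ be a child of $s$. Suppose $Q$ is winning over $P$ and $Q\setminus P$ is disjoint from $K^*_s$. Then there is a chain*
$$P=Q_0\subsetneq Q_1\subsetneq\dots\subsetneq Q_k=Q$$
*in which each layer $L_q=Q_q\setminus Q_{q-1}$ has one of three types:*

1. *$L_q\subseteq K_c$.*
2. *$L_q$ is disjoint from $K_c$, and $L_q\subseteq\mathrm{Pre}(Q_{q-1})$.*
3. *For some child $s_q$ of $c$, the layer $L_q$ is disjoint from $K^*_{s_q}$, and $Q_q$ is winning over $Q_{q-1}$.*

**Proof.** If $(Q\setminus P)\cap K_c$ is nonempty, take it as the first layer. Now suppose that the chain has reached $Q'\ne Q$, and put $R=Q\setminus Q'$. Then $R$ is disjoint from $K^*_c$. We show that another layer exists.

If $R$ meets $\mathrm{Pre}(Q')$, the intersection is a layer of type 2. So assume it does not. By (5):

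- each of Eve's vertices in $R$ has a successor in $R$ and none in $Q'$;
- each of Adam's vertices in $R$ has a successor in $R$, and all its successors are in $Q$.

Thus $R$ induces an arena.

For a child $s'$ of $c$, let $R_{s'}$ be the set of vertices of this arena from which Adam cannot force a visit to $K_{s'}$. This set is disjoint from $K^*_{s'}$ and induces a possibly empty arena. Adam has no edge from $R_{s'}$ to $R\setminus R_{s'}$.

Let $L$ be Eve's winning region for $\Phi$ in $R_{s'}$. Her winning strategy keeps the play in $L$ unless Adam moves to $Q'$. Hence $Q'\cup L$ is winning over $Q'$. If $L$ is nonempty for some $s'$, it is a layer of type 3.

Otherwise, by determinacy, Adam wins from every vertex of every arena $R_{s'}$. He can then win the arena $R$ by playing in phases that cycle through the children $s'$ of $c$. In the phase for $s'$, he follows his winning strategy in $R_{s'}$ while the play is there. Once the play is outside $R_{s'}$, he forces a visit to $K_{s'}$. The next phase begins after one further move within $R$.

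If some phase lasts forever, the play is not in $\Phi$. If every phase ends, the play settles at $c$, which has odd height, so again it is not in $\Phi$.

Play this strategy, from a vertex of $R$, against Eve's strategy witnessing that $Q$ is winning over $P$. Her moves stay in $Q$ and cannot enter $Q'$. So the play stays in $R$ forever and is not in $\Phi$, a contradiction. ∎

### 6.2 Assigning ranks

For $P\subseteq Q$, define the weight
$$w(P,Q)=|Q\setminus P|+|\mathrm{Pre}(Q)\setminus\mathrm{Pre}(P)|.$$
Weights add along chains, and $w(\emptyset,W)\le2n$.

We define a recursive procedure $\mathrm{Place}(s,T,P,Q)$ with the following preconditions:

- $s$ is a node of $Z$ of height $2g\ge2$;
- $Q$ is winning over $P$, and $Q\setminus P$ is disjoint from $K^*_s$;
- $T$ is a subtree of $U$ that is a copy of $U(g,j)$, with $w(P,Q)\le2^j$.

The procedure assigns a leaf of $T$ to $y_{v,\lambda}$ for every $v\in Q\setminus P$ and every leaf $\lambda$ below $s$.

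It treats each child $c$ of $s$ separately, using all of $T$ each time. Take the chain given by Lemma 5, with a fixed type for each layer. Apply Lemma 3 to the weights $w(Q_{q-1},Q_q)$ to get intervals $M_q$ and $B_q$ in $T$. For each layer $L_q$, do the following.

> **(a)** If the layer has type 3, first treat the leaves below $s_q$.
> - If $g=1$, then $s_q$ is a leaf $\lambda$. Set $y_{v,\lambda}=\mathrm{peak}(M_q)$ for all $v\in L_q$.
> - If $g\ge2$, call $\mathrm{Place}(s_q,T_q,Q_{q-1},Q_q)$, where $T_q$ is the child subtree of $T$ with leaf set $M_q$.
>
> **(b)** For every leaf $\lambda$ below $c$ not treated in (a), set $y_{v,\lambda}=\mathrm{peak}(B_q)$ for all $v\in L_q$.

Lemmas 3 and 5 supply the preconditions of the recursive call.

Run $\mathrm{Place}(\text{root},U,\emptyset,W)$, and set $y_{v,\lambda}=\infty$ for $v\notin W$. Let $x_{v,\lambda}$ be the minimum of $y_{u,\lambda}$ over the successors $u$ of $v$ if Eve owns $v$, and the maximum if Adam does. Define $y_{v,c}$ by equality in (3).

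**Lemma 6.** *This assignment is a spread solution.*

**Proof.** The arc constraints, the min-variable constraints and (3) hold by definition. The constraints for $F$ hold because $F\cap W=\emptyset$. Constraint (4) is trivial for $v\notin W$. It remains to check (4) on $W$ and to check spread.

Induction from the top call gives the following facts for each call $\mathrm{Place}(s,T,P,Q)$.

- **(P1)** For every leaf $\lambda$ below $s$, the values $y_{\cdot,\lambda}$ on $P$ lie to the left of $T$, and those on $Q\setminus P$ lie in $T$.
- **(P2)** For every leaf $\lambda$ below a child $c$ of $s$, the values $y_{\cdot,\lambda}$ on the layer $L_q$ for $c$ lie in $M_q\cup B_q$. Hence those on $Q_{q-1}$ lie to the left of $M_q$.

*Constraint (4).* Consider the call that directly assigns $y_{v,\lambda}=r$. Let $c$ be the child of $s$ above $\lambda$, and let $L_q$ be the layer containing $v$. Write $p=p(\lambda,v)$ and $\lambda'=\delta(\lambda,v)$. Since $v\notin K^*_s$, we have $p\le2g$, with equality exactly when $v\in K_c$. There are four cases.

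*Type 1.* Here $p=2g$, and $\lambda'$ is below $s$. By (5) and (P1), $x_{v,\lambda'}$ lies in $T$ or to its left. The ancestor of $r$ at height $g$ is the root of $T$. So $r\rhd_{2g}x_{v,\lambda'}$.

*Type 2.* Here $p\le2g-1$, and $\lambda'$ is below $c$. Since $v\in\mathrm{Pre}(Q_{q-1})$, (P2) puts $x_{v,\lambda'}$ to the left of $M_q$, while $r\in B_q$. At height $g-1$, the ancestor of $r$ is therefore strictly to the right of the ancestor of $x_{v,\lambda'}$. This is immediate for $g=1$. For $g\ge2$ it holds because $B_q$ is the whole leaf set of a child of the root of $T$. The same strict order holds at all lower heights, so $r\rhd_p x_{v,\lambda'}$.

*Type 3, assigned in (a).* Here $g=1$ and $v\notin K^*_\lambda$, so $p=0$ and $\lambda'=\lambda$. By (5), $v\in\mathrm{Pre}(Q_q)$. All values $y_{\cdot,\lambda}$ on $Q_q$ are at most $r$. So $x_{v,\lambda}\le r$, that is, $r\rhd_0x_{v,\lambda}$.

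*Type 3, assigned in (b).* Any leaf $\lambda''$ below $s_q$ has $y_{v,\lambda''}\in M_q$. Hence $y_{v,c}$ lies to the left of $B_q$. As for type 2, this gives $r\rhd_{2g-1}y_{v,c}$. Since $\mathrm{ht}(c)=2g-1$, the term of (4) for $c$ is at most $r$.

*Spread.* Fix a leaf $\lambda$. Each recursive call relevant to $\lambda$ refines one step $Q_{q-1}\subsetneq Q_q$ of a chain and uses only ranks in $M_q$. So the direct assignments for $\lambda$ give a chain and disjoint intervals
$$\emptyset=S_0\subsetneq\dots\subsetneq S_k=W,\qquad J_1<\dots<J_k,$$
such that $|J_i|\ge w(S_{i-1},S_i)$ and $y_{v,\lambda}=\mathrm{peak}(J_i)$ for $v\in S_i\setminus S_{i-1}$.

It follows that $x_{v,\lambda}=\mathrm{peak}(J_i)$ exactly when $v\in\mathrm{Pre}(S_i)\setminus\mathrm{Pre}(S_{i-1})$. Among the $2n$ variables with index $\lambda$, exactly $w(S_{i-1},S_i)\le|J_i|$ therefore have the value $\mathrm{peak}(J_i)$. No other finite values occur.

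By (1), every $J_i$ whose peak is in $I_t$ is contained in $I_t$. These intervals are disjoint, so at most $|I_t|$ variables with index $\lambda$ have values in $I_t$. Every arc joins two variables with the same index $\lambda$. Hence the solution is spread. ∎

### 6.3 Proof of Theorem 1

Apply Lemma 2 to the system of Section 5, and let $\ell$ be the output. Fix any leaf $\lambda$. If $\ell(y_{v,\lambda})<\infty$, then $v\in W$ by Lemma 4. If $v\in W$, then $\ell(y_{v,\lambda})<\infty$, because $\ell$ is below the spread solution of Lemma 6. So the algorithm finds $W$, and Lemma 4 gives the strategy.

The system has $zm$ arcs, $O(hzn)$ variables and $O(hzn)$ terms in side constraints. Building it and extracting the strategy take time $O(zm+hzn+hN)$.

For each leaf $\lambda$, the in-degrees of the $2n$ variables with index $\lambda$ sum to $m$. By concavity,
$$\sum_b\log(1+\deg b)\le2zn\log\Bigl(1+\frac m{2n}\Bigr).$$
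Since $n\le m\le n^2\le nN$, the total time is $O\bigl(znN(h+\log(2m/n))\bigr)$. Substituting (2) proves the theorem. ∎

## 7. Consequences

### Standard objectives

The binomial coefficient in Theorem 1 equals 1 for $h=1$. It is $O(\log^{h-1}n)$ for fixed $h$, and $n^{o(1)}$ for $h=o(\log n)$. It is also at most $h^2\binom{\lceil\log n\rceil+h-1}{h-1}$.

With the condition trees of Section 2, these estimates give the GR(1), parity and Streett rows of the table. For parity we take the priorities to be $0,\dots,d-1$, so $h=\lfloor d/2\rfloor$. If the least priority is odd, exchanging the players and shifting the priorities gives the winning regions within the same bound.

**Corollary 7.** *The following problems can be solved deterministically in time $\tilde O(n^2)$:*

1. *games on $n$ labelled vertices with any fixed ω-regular objective over the labels;*
2. *model checking any fixed modal μ-calculus formula on a transition system with $n$ states.*

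**Proof.** For the first problem, take the product with a fixed deterministic parity automaton. For the second, take the standard model-checking game [10], whose vertices are pairs of a state and a subformula. Each construction gives a parity game with $O(n)$ vertices and $O(1)$ priorities. ∎

### Dropping assumptions online

**Corollary 8.** *The winning region of a GR(1) game can be maintained in total time $O(k_1k_2n^2\log n)$ under any sequence of the following updates:*

- *add a new vertex to an assumption set $A_i$;*
- *add a new edge leaving one of Adam's vertices;*
- *add a new vertex to the forbidden set $F$.*

*The updates range over the fixed vertex set $V$. In particular, an assumption can be dropped by enlarging it to $V$.*

**Proof.** A new edge of Adam adds arcs leaving $y$-variables, which are not min-variables. A new forbidden vertex adds side constraints.

Adding $v$ to $A_i$ leaves $\delta$ unchanged and changes some priorities $p(\lambda,v)$ from 0 to 1. Since $f_1\ge f_0$, the new constraint (4) implies the old one, so we can simply add it. This happens at most once for each pair $(v,\lambda)$.

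After each update, the system has the same arcs and the same solutions as the system of the current game. The result follows from the incremental part of Lemma 2 and from Lemmas 4 and 6. ∎

### Graceful strategies

Let $\mathbf A$ be a family of $k_1\ge1$ assumptions and $\mathbf G$ a family of $k_2$ guarantees. Put $\psi=\bigwedge_{A\in\mathbf A}\mathsf{GF}A$. Let $\varphi$ be the GR(1) objective with assumptions $\mathbf A'\subseteq\mathbf A$ and guarantees $\mathbf G'\subseteq\mathbf G$, and let $F\subseteq V$.

A strategy is *graceful* from a vertex if both of the following hold for plays starting there:

- every play consistent with it satisfies $\varphi$ and avoids $F$;
- every finite history consistent with it extends to a consistent play satisfying $\psi$.

These are the obliging games solved in [19], where the bound per game is $O(n^{k_1+1}m(k_1k_2)^{k_1+2}(k_1+1)!)$. Other algorithms for obliging GR(1) games appear in [8, 13, 20]. All previous bounds we know of are at least of order $mn$.

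**Corollary 9.** *The vertices from which a graceful strategy exists, and a finite-memory graceful strategy, can be computed in time $O(k_1(k_1+k_2)n^2\log^2n)$.*

**Proof.** We use a variant of the reduction of Chatterjee, Horn and Löding [8] that creates only $O(n)$ vertices.

Replace the outgoing edges of each vertex $v$ of Adam by edges to two new vertices, $v^{\mathrm E}$ owned by Eve and $v^{\mathrm A}$ owned by Adam. Both have the original successors of $v$. Thus Adam either delegates his move to Eve or makes it himself. Let $D$ be the set of all vertices $v^{\mathrm A}$. In the new game, Eve must avoid $F$ and satisfy
$$\Phi=\varphi\wedge(\mathsf{GF}D\vee\psi).$$

Suppose Eve has a graceful strategy. In the new game she keeps a consistent play that satisfies $\psi$ and extends the projection of the current history. She follows this play at her own vertices and on delegated moves, and chooses a new one after each move out of $D$. The projected play is consistent with her graceful strategy, so it satisfies $\varphi$ and avoids $F$. If $D$ is visited only finitely often, it also satisfies $\psi$. So she wins the new game.

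Conversely, suppose Eve wins the new game. She simulates her strategy in the original arena. When Adam moves from $v$ to $u$, she treats the move as delegated if she would have chosen $u$ at $v^{\mathrm E}$, and as passing through $v^{\mathrm A}$ otherwise. Every resulting play satisfies $\varphi$ and avoids $F$. After any history, Adam can always make the move Eve would choose. The simulated play then visits $D$ only finitely often, so it satisfies $\psi$. Hence the strategy is graceful.

It remains to describe $\Phi$ by a condition tree. Let $\widehat{\mathbf G}=\mathbf G'\cup\{A\cup D:A\in\mathbf A\}$. Violating an assumption in $\mathbf A'$ violates $\psi$, so
$$\Phi\ \equiv\ \bigwedge_{G\in\widehat{\mathbf G}}\mathsf{GF}G\ \ \vee\ \ \Bigl(\mathsf{GF}D\wedge\bigvee_{A\in\mathbf A'}\neg\mathsf{GF}A\Bigr).$$
If $\mathbf A'$ is empty, use the set of all vertices as its only member in this formula.

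Give the root one child for each $G\in\widehat{\mathbf G}$. Give each of these one child for each $A\in\mathbf A'$. Below each such node put a node carrying $D$, and below that a leaf carrying all vertices.

Plays settling at height 4 or 2 satisfy $\Phi$. Plays settling at height 3 or 1 do not, and no play settles at a leaf. So this tree describes $\Phi$, with $h=2$ and $z\le k_1(k_1+k_2)$. Theorem 1 applies. ∎

## 8. Limits of the result

The algorithm works on explicit graphs, and we make no claim about symbolic representations. It uses $O(hznN)$ words of space. Its strategies have one memory state per leaf of the condition tree, whereas those of [12] use optimal memory. For Büchi games on dense graphs it is a logarithmic factor slower than [6].

When $m=O(n)$, our bounds do not improve on the classical ones. To our knowledge it remains open whether sparse Büchi games can be solved in time $O(n^{2-\varepsilon})$; the known improvement there is by a logarithmic factor [14]. For background on these games, see [1].
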